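\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\uu}{\boldsymbol{u}}
\newcommand{\vv}{\boldsymbol{v}}
\newcommand{\ww}{\boldsymbol{w}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\cc}{\boldsymbol{c}}
\newcommand{\BB}{\boldsymbol{B}}
\newcommand{\FF}{\boldsymbol{F}}
\newcommand{\GG}{\boldsymbol{G}}
\newcommand{\eone}{\boldsymbol{e}_1}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
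\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Local existence and blow-up for non-resistive MHD]{The sharp range of local existence, and finite-time blow-up, for the non-resistive MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $n\ge2$, $r\ge0$ and $s>0$, we show that the viscous, non-resistive magnetohydrodynamics (MHD) equations on $\R^n$ are locally well-posed for $(\uu_0,\BB_0)\in H^r\times H^s$ if and only if $s>n/2$ and $|r-s|\le1$. For all other exponents, generic data admit no solution that stays bounded in the space for any positive time. In particular existence fails in $H^{n/2}$, even for a fluid initially at rest, which confirms a conjecture of Fefferman, McCormick, Robinson \& Rodrigo (J.\ Funct.\ Anal.\ \textbf{267}(4), 1035--1056, 2014). We also construct, in every dimension $n\ge2$, a compactly supported H\"older continuous magnetic field, lying in a class where the equations are locally well-posed, whose solution blows up in finite time.
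\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the pairs of Sobolev spaces in which the non-resistive MHD equations
\begin{subequations}\label{eqn:MHD}
\begin{align}
\pd_t\uu+(\uu\cdot\nabla)\uu-\nu\Delta\uu+\nabla p_*&=(\BB\cdot\nabla)\BB,\\
\pd_t\BB+(\uu\cdot\nabla)\BB&=(\BB\cdot\nabla)\uu,\label{eqn:MHD-B}\\
\Div\uu=\Div\BB&=0
\end{align}
\end{subequations}
can be solved locally in time on $\R^n$, $n\ge2$. By rescaling we take $\nu=1$. Let $\HH^{r,s}$ be the space of divergence-free pairs $(\uu,\BB)\in H^r\times H^s$. A \emph{weak solution} on $[0,T]$ is a distributional solution that is weakly continuous in $L^2\times L^2$ and satisfies, for all $t\in[0,T]$,
\[
\norm{\uu(t)}_{L^2}^2+\norm{\BB(t)}_{L^2}^2+2\int_0^t\norm{\nabla\uu}_{L^2}^2\le\norm{\uu_0}_{L^2}^2+\norm{\BB_0}_{L^2}^2 .
\]
Our first main result is the following.

\begin{thm}\label{thm:Main}
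Let $n\ge2$, $r\ge0$ and $s>0$.
\begin{enumerate}
\item[(i)] Suppose that $s>n/2$ and $|r-s|\le1$. For each $R>0$ there is a $T_*>0$ such that every datum of norm at most $R$ in $\HH^{r,s}$ has exactly one weak solution on $[0,T_*]$. This solution lies in $C([0,T_*];\HH^{r,s})$, and in that space it depends continuously on the datum.
\item[(ii)] For every other pair $(r,s)$ there is a dense $G_\delta$ set of data in $\HH^{r,s}$ that have no weak solution in $L^\infty(0,T;\HH^{r,s})$ for any $T>0$.
\end{enumerate}
\end{thm}

For $s\le n/2$ the failure is caused by the magnetic field alone, and the same proof gives the following.

\begin{cor}\label{cor:Rest}
Let $0<s\le n/2$ and $\uu_0=0$. There are continuous divergence-free fields $\BB_0$, supported in any given ball and arbitrarily small in $H^s\cap L^\infty$, such that for no $T>0$ is there a weak solution with $\BB\in L^\infty(0,T;H^s)$. When $s=n/2$, these data have no distributional solution at all with $\uu,\BB\in L^\infty(0,T;H^{n/2})$.
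\end{cor}

For $n=2,3$ and $s>n/2$, \citet{FMRR14} proved local existence and uniqueness in $\HH^{s,s}$, and conjectured that \eqref{eqn:MHD} is ill-posed in $H^{n/2}$. The velocity exponent was lowered to $r>s-1$ by \citet{FMRR17} and to $r=s-1$ by \citet{Li18}, and continuous dependence in $\HH^{s,s}$ is due to \citet{LYZ23}. Part (i) is therefore a modest extension of known results, and the substance of Theorem~\ref{thm:Main} is part (ii). In the Besov scale, \citet{CMRR16} proved local existence in $B^{n/2-1}_{2,1}\times B^{n/2}_{2,1}$. \citet{LTY17} proved existence and uniqueness in $\dot B^{n/q-1}_{q,1}\times\dot B^{n/q}_{q,1}$ for $1\le q\le2n$, and \citet{YLY20} added continuous dependence.

In the negative direction, norm inflation at the zero datum is known in $\HH^{n/2-1,n/2}$ \citep{CNY24}, in $\HH^{s-1,s}$ for $n=3$ and $1<s<3/2$ \citep{WYY26}, in $\HH^{r,s}$ for $n=2,3$, $s>n/2$ and $r<s-1$ \citep{Wang26}, and in $\dot B^{-1}_{\infty,1}\times\dot B^0_{\infty,1}$ \citep{BGG26}. In each of these spaces the velocity is at least one derivative rougher than the magnetic field. They do not include the space $\HH^{n/2,n/2}$ of the original conjecture.

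The main difficulty is that when $\uu_0$ is smooth, any large deformation of the fluid has to be driven by the Lorentz force, against the viscosity. For a field made of bumps of amplitude $h$ on $N$ consecutive dyadic annuli, the resulting strain at the origin is of order $Nh^2$. This is only the square of the $H^{n/2}$ norm. If the same bumps are laid over a uniform field of strength $\eps$, however, the strain is of order $\eps Nh$, which can be large while the $H^{n/2}$ norm is small. We compute the flow of such data up to a uniformly small error, and obtain the following.

\begin{thm}\label{thm:Inflation}
Let $0<s\le n/2$, let $\uu_0,\BB_0\in C_c^\infty$ be divergence-free, and let $\Omega$ be an open ball disjoint from $\supp\BB_0$. For every $\delta>0$ there are a time $t\in(0,\delta)$ and a divergence-free $\ww\in C_c^\infty(\Omega)$, with $\norm{\ww}_{H^s}+\norm{\ww}_{L^\infty}<\delta$, such that the solution with data $(\uu_0,\BB_0+\ww)$ is smooth on $[0,t]$ and $\norm{\BB(t)}_{H^s}>1/\delta$.
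\end{thm}

It is natural to ask whether the local solutions above are in fact global, at least in two dimensions. Our second main result shows that those of \citet{LTY17} need not be, as soon as $q>n$.

\begin{thm}\label{thm:Blowup}
Let $n\ge2$ and $n<q\le2n$. There exist $s\in(n/q,1)$, $T_*\in(0,\infty)$ and a compactly supported divergence-free $\BB_0\in W^{s,q}(\R^n)$, smooth away from the origin, with the following property. The equations \eqref{eqn:MHD} with data $(0,\BB_0)$ have a unique solution in $C([0,T_*);W^{s+1,q}\times W^{s,q})$. Its energy and velocity are bounded, and for some $c,C>0$,
\[
c\,(T_*-t)^{-1/2}\le\norm{\BB(t)}_{L^\infty}\le C\,(T_*-t)^{-1/2},\qquad 0\le t<T_*.
\]
\end{thm}

We know of no earlier example of blow-up for \eqref{eqn:MHD}, without forcing, in a class where it is locally well-posed. The field $\BB_0$ is H\"older continuous but is not in $H^{n/2}$, so the question for the data of Theorem~\ref{thm:Main}(i) is not settled here.

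Several of our ideas come from work on the Euler equations. Producing a large deformation first, and then exploiting it with a small perturbation, is the strategy of \citet{BL15}. That structures at larger scales act on smaller ones through a hyperbolic linear flow is central to \citet{KS14} and \citet{EJ17}. The use of a small H\"older exponent to make this the dominant interaction is due to \citet{Elg21}, and blow-up by infinitely many separated layers governed by a system of ODEs is due to \citet{CMZ23}.

The paper is organised as follows. Section~\ref{sec:Estimates} collects estimates for smooth solutions. We prove Theorem~\ref{thm:Inflation} in Section~\ref{sec:Inflation}, Theorem~\ref{thm:Main} and Corollary~\ref{cor:Rest} in Section~\ref{sec:Main}, and Theorem~\ref{thm:Blowup} in Section~\ref{sec:Blowup}. Each of the two constructions needs a profile whose strain has the right sign, and these are built in Appendix~\ref{app:Profiles}.

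\section{Estimates for smooth solutions}\label{sec:Estimates}

A solution is \emph{smooth} on $[0,T]$ if it lies in $C^\infty([0,T];H^k)$ for every $k$. By the classical energy method, divergence-free data in $\bigcap_kH^k$ have a unique smooth solution, which persists while its $H^k$ norm is bounded for one integer $k>n/2+1$ (as in \citealp[Chapter 3]{MB02}). We write $\norm{\cdot}_p$ for the $L^p(\R^n)$ norm, $L^aL^p$ for $L^a(0,T;L^p)$, and $\PP$ for the Leray projector.

\subsection{Propagation of regularity and stability}
Let $\Delta_j$ ($j\ge-1$) and $S_j$ be the inhomogeneous Littlewood--Paley operators, and let $2\le q<\infty$. Given weights $1\le\omega_j\le\omega_{j+1}\le2\omega_j$, put $|x|_s=\norm{(2^{js}\omega_jx_j)_j}_{\ell^2}$ for a sequence $x$, and $\norm{f}_{(s)}=|(\norm{\Delta_jf}_q)_j|_s$. When $\omega_j\equiv1$ this is the norm of $B^s_{q,2}$, which is $H^s$ if $q=2$. For a smooth solution on $[0,T]$ set
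\begin{gather*}
\beta_j=\norm{\Delta_j\BB}_{L^\infty L^q},\qquad v_j=\norm{\Delta_j\uu}_{L^\infty L^q},\qquad U_j=2^{-j}v_j+2^j\norm{\Delta_j\uu}_{L^1L^q},\\
M=\norm{\BB}_{L^\infty L^\infty},\qquad\Theta=TM^2+\norm{\uu}_{L^2L^\infty}+\norm{\nabla\uu}_{L^1L^\infty}.
\end{gather*}
Note that $\norm{\Delta_j\uu}_{L^2L^q}\le U_j$.

\begin{lemma}\label{lem:Tame}
Let $r,s>0$ with $|r-s|\le1$. There are $\Theta_0\in(0,1)$ and $C$, depending only on $n,q,r,s$, such that if $T\le1$ and $\Theta\le\Theta_0$ then
\[
|U|_s+|\beta|_s+|v|_r\le C(1+M)^2\big(\norm{\uu_0}_{(r)}+\norm{\BB_0}_{(s)}\big).
\]
\end{lemma}

\begin{proof}
Bony's decomposition gives $\norm{\Delta_j(f\otimes f)}_q\le C\norm{f}_\infty\sum_{k\ge j-5}\norm{\Delta_kf}_q$ and
\[
\norm{[\Delta_j,\uu\cdot\nabla]\BB}_q+\norm{\Delta_j(\BB\cdot\nabla\uu)}_q\le C\sum_{k\ge j-5}\big(\norm{\nabla\uu}_\infty\norm{\Delta_k\BB}_q+2^kM\norm{\Delta_k\uu}_q\big).
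\]
Indeed, the commutator equals $\sum_k[\Delta_j,S_{k-1}\uu\cdot\nabla]\Delta_k\BB+\sum_k[\Delta_j,\Delta_k\uu\cdot\nabla]S_{k+2}\BB$. In the first sum $|k-j|\le4$ and we use \citet[Lemma 2.97]{BCD11}. In the second $k\ge j-5$ and Bernstein's inequality suffices.

Since $\norm{e^{t\Delta}\Delta_jf}_q\le Ce^{-c4^jt}\norm{\Delta_jf}_q$ for $t\le1$, Duhamel's formula gives
\begin{align*}
U_j&\le C\big(2^{-j}\norm{\Delta_j\uu_0}_q+\norm{\Delta_j(\BB\otimes\BB-\uu\otimes\uu)}_{L^1L^q}\big),\\
v_j&\le C\big(\norm{\Delta_j\uu_0}_q+2^{-j}\norm{\Delta_j(\BB\otimes\BB)}_{L^\infty L^q}+\norm{\Delta_j(\uu\otimes\uu)}_{L^2L^q}\big).
\end{align*}
We bound $\beta_j$ by applying $\Delta_j$ to \eqref{eqn:MHD-B} and integrating along the flow. The map $x\mapsto(\sum_{k\ge j-5}x_k)_j$ is bounded for $|\cdot|_s$ and $|\cdot|_r$, uniformly in the weights. Hence
\begin{align*}
|U|_s&\le C\big(\norm{\uu_0}_{(r)}+TM|\beta|_s+\Theta|U|_s\big),\\
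|\beta|_s&\le C\big(\norm{\BB_0}_{(s)}+\Theta|\beta|_s+M|U|_s\big),\\
|v|_r&\le C\big(\norm{\uu_0}_{(r)}+M|\beta|_s+\Theta|v|_r\big),
\end{align*}
where the first line uses $r\ge s-1$ and the third uses $r\le s+1$. Absorb the terms containing $\Theta$, insert the first line in the second, and use $TM^2\le\Theta_0$.
\end{proof}

Subdividing the time interval, we obtain a continuation criterion.

\begin{cor}\label{cor:Continue}
Suppose that a solution is smooth on $[0,T)$, $T<\infty$, and that $\norm{\BB}_{L^\infty L^\infty}+\norm{\uu}_{L^2L^\infty}+\norm{\nabla\uu}_{L^1L^\infty}\le K$. For $r,s$ as in Lemma~\ref{lem:Tame}, its norm in $B^r_{q,2}\times B^s_{q,2}$ grows by at most a factor $C(K,T,n,q,r,s)$. In particular it extends smoothly beyond $T$.
\end{cor}

\begin{lemma}\label{lem:Stability}
Let $s>n/2$, let $(\uu,\BB)$ be a smooth solution and let $(\uu+\vv,\BB+\bb)$ be a weak solution. Then
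\[
\norm{(\vv,\bb)(t)}_2\le\norm{(\vv,\bb)(0)}_2\exp\Big(C\int_0^t\big(1+\norm{\nabla\uu}_\infty+\norm{\BB}_{H^s}^2\big)\Big).
\]
\end{lemma}

\begin{proof}
Use the smooth solution as a test function for the weak one, and combine the result with the two energy relations. This bounds $\frac12\norm{(\vv,\bb)}_2^2\big|_0^t+\int_0^t\norm{\nabla\vv}_2^2$ by
\[
\int_0^t\!\!\int(\bb\cdot\nabla\uu)\cdot\bb-(\vv\cdot\nabla\uu)\cdot\vv+(\bb\cdot\nabla\BB)\cdot\vv-(\vv\cdot\nabla\BB)\cdot\bb .
\]
As $H^{s-1}\subset L^p$ for some $p>n$, we have $\norm{|\vv||\nabla\BB|}_2\le C\norm{\vv}_{H^1}\norm{\BB}_{H^s}$. Now apply the inequalities of Young and Gronwall.
\end{proof}

\subsection{Reduction to the Stokes equations}
Let $\FF=(\BB\cdot\nabla)\BB$, $\dot\uu=\pd_t\uu+(\uu\cdot\nabla)\uu$ and $\TT=\nabla(-\Delta)^{-1}\PP$, so that
\begin{equation}\label{eqn:Stokes}
\nabla\uu=\TT\FF-\TT\dot\uu .
\end{equation}
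The kernel of $\TT$ is smooth away from $0$ and homogeneous of degree $1-n$, and $\nabla\TT$ is a Calder\'on--Zygmund operator. Writing $\norm{\cdot}_{n,1}$ for the norm of the Lorentz space $L^{n,1}$, which contains $L^{3/2}\cap L^{2n}$, we therefore have
\begin{equation}\label{eqn:TBounds}
\norm{\TT f}_\infty+\norm{\nabla\TT f}_{n,1}\le C\norm{f}_{n,1},\qquad\norm{\nabla\TT f}_{2n}\le C\norm{f}_{2n}.
\end{equation}
For a tensor field $\Sigma\in C_c^\infty$ and $x\notin\supp\Sigma$,
\begin{equation}\label{eqn:Kernel}
\TT(\Div\Sigma)(x)=\int\KK(\tilde x-x)\Sigma(\tilde x)\rd\tilde x,
\end{equation}
where $\KK$ is smooth away from $0$ and homogeneous of degree $-n$.

The next lemma shows that the inertial term in \eqref{eqn:Stokes} is controlled without any derivative of $\BB$.

\begin{lemma}\label{lem:Inertia}
For a smooth solution on $[0,T]$, with $T\le1$ and data in $C_c^\infty$, put
\[
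\kappa=\norm{\uu_0}_{W^{2,3/2}\cap W^{2,\infty}}+\sup_{[0,T]}\norm{\BB}_{L^2\cap L^{8n}},\qquad\eta=T^{1/2}\kappa(1+\kappa)^5 .
\]
There is a $C=C(n)$ such that, if $\eta\le1/C$, then
\[
\norm{\uu}_{L^\infty L^\infty}\le C\kappa(1+\kappa)\qquad\text{and}\qquad\int_0^T\norm{\dot\uu}_{L^{3/2}\cap L^{2n}}\le C\eta .
\]
\end{lemma}

\begin{proof}
Let $\Sigma=\BB\otimes\BB$ and $\mathcal Df(t)=\int_0^te^{(t-\tau)\Delta}\PP f(\tau)\rd\tau$. We use maximal regularity: $\nabla^2\mathcal D$ and $\pd_t\mathcal D$ are bounded on $L^2L^p$ for $1<p<\infty$ \citep[Chapter 7]{LR02}.

We have $\uu=e^{t\Delta}\uu_0+\mathcal D\Div(\Sigma-\uu\otimes\uu)$. The bound $\norm{e^{t\Delta}\PP\Div f}_\infty\le Ct^{-1/2-n/(2p)}\norm{f}_p$, with $p=2n$ and $p=\infty$, gives
\[
\norm{\uu}_{L^\infty L^\infty}\le C\kappa(1+\kappa)+CT^{1/2}\norm{\uu}_{L^\infty L^\infty}^2 .
\]
The first claim follows by continuity in $T$. The energy identity gives $\norm{\uu}_2\le C\kappa$, so maximal regularity yields $\norm{\nabla\uu}_{L^2L^p}\le C\kappa(1+\kappa)^3$ for $3/2\le p\le4n$.

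Now let $p\in\{3/2,2n\}$. Differentiating Duhamel's formula in time,
\[
\pd_t\uu=e^{t\Delta}\Delta\uu_0-\pd_t\mathcal D(\uu\cdot\nabla\uu)+e^{t\Delta}\PP\Div\Sigma(0)+\mathcal D\Div\pd_t\Sigma,
\]
where $\pd_t\Sigma=-\sum_k\pd_k(u_k\Sigma)+(\nabla\uu)\Sigma+\Sigma(\nabla\uu)^T$ by \eqref{eqn:MHD-B}. Each of $|\uu||\nabla\uu|$, $|\uu||\Sigma|$ and $|\nabla\uu||\Sigma|$ is bounded in $L^2L^p$ by $C\kappa(1+\kappa)^5$. So, therefore, are the first, second and fourth terms on the right. The third has $L^p$ norm at most $Ct^{-1/2}\kappa^2$. Integrating in time proves the second claim.
\end{proof}

\subsection{The flow map}
Let $X(t,y)$ be the flow of $\uu$, which preserves volume. Define the push-forward of a vector field by $(X_*\vv)\circ X=(\nabla X)\vv$. It preserves the divergence-free condition, and $\BB=X_*\BB_0$. By the chain rule,
\begin{equation}\label{eqn:Chain}
\big((X_*\vv\cdot\nabla)X_*\ww\big)\circ X=(\nabla X)(\vv\cdot\nabla\ww)+\nabla^2X[\vv,\ww].
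\end{equation}
We write $x=(x_1,x')\in\R\times\R^{n-1}$ and
\[
\vartheta=\tfrac1{n-1},\qquad E=\operatorname{diag}(1,-\vartheta,\dots,-\vartheta),\qquad D(a)=e^{aE}.
\]
For a scalar $\phi$, the field $V[\phi]=(\Div'(x'\phi),-x'\pd_1\phi)$ is divergence-free. Finally, if $f(Qx)=Qf(x)$ for all $Q\in O(n-1)$ acting on $x'$, then $\TT f(0)$ is trace-free and commutes with every such $Q$. It is therefore a multiple of $E$.

\section{Norm inflation driven by the magnetic field}\label{sec:Inflation}

In this section we prove Theorem~\ref{thm:Inflation}. The bumps are copies of the following profile, whose construction we postpone to Appendix~\ref{app:Profiles}.

\begin{lemma}\label{lem:Profile1}
There are a divergence-free $\bb\in C_c^\infty(\{\frac12<|y|<1\})$ and a smooth $\mathcal S_1\colon[0,\infty)\to(0,\infty)$ such that $\TT\big(e^a\pd_1(D(a)_*\bb)\big)(0)=\mathcal S_1(a)E$ for all $a\ge0$.
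\end{lemma}

We may assume that $\Omega=\{|y|<2r_0\}$ with $r_0\le1$. We shall choose $\eps$ small, then $a^*$ large, and finally let $N\to\infty$. Put
\[
r_j=2^{-j}r_0,\qquad h=N^{-3/4},\qquad L=Nh=N^{1/4},\qquad\mu=r_N/N,
\]
and define $m\ge1$ by $\mu^{n/2-s}m^s=1$. Fix a divergence-free $\Phi\in C_c^\infty(\{|y|<2\})$ equal to $\eone$ for $|y|\le1$, and a non-zero $\psi_0\in C_c^\infty(\{|y|<1\})$. Let
\[
\psi(y)=\eps\mu m^{-1}\psi_0(y/\mu)\sin(my_2/\mu),\qquad\cc=(\pd_2\psi,-\pd_1\psi,0,\dots,0).
\]
The perturbed magnetic field is $\BB_0+\ww=\GG+h\sum_{j=0}^{N-1}\bb_j$, where
\[
\bb_j=\bb(\cdot/r_j),\qquad\GG=\BB_0+\eps\Phi(\cdot/r_0)-\eps\Phi(4\,\cdot/r_N)+\cc .
\]
The $\bb_j$ have disjoint supports, on which $\GG=\eps\eone$. For $|y|\le r_N/4$ the whole field equals $\cc$.

We have $\norm{\cc}_{H^s}+\norm{\cc}_\infty\le C\eps$ by the choice of $m$, and the two copies of $\Phi$ are bounded in $H^{n/2}$. Also $\norm{\Delta_k\bb_j}_{H^{n/2}}\le C2^{-|k-j|}$, so $\norm{\sum_j\bb_j}_{H^{n/2}}\le CN^{1/2}$. Hence
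\begin{equation}\label{eqn:Small}
\norm{\ww}_{H^s}+\norm{\ww}_\infty\le C(\eps+N^{-1/4}),
\end{equation}
with $C$ independent of $\eps$ and $N$.

We compare the flow with the solution of the triangular system
\[
\dot a_k=\eps h\sum_{0\le j<k}\mathcal S_1(a_j),\qquad a_k(0)=0,\qquad0\le k\le N .
\]
Since $\mathcal S_1>0$, we have $0=a_0\le a_1\le\dots\le a_N$, and $a_N$ reaches $a^*$ at a time $t_N\le a^*/(\eps L\min_{[0,a^*]}\mathcal S_1)$. Let $k(y)=\#\{1\le j\le N:|y|\le r_j\}$, so that $k=j$ on $\supp\bb_j$ and $k=N$ on $\supp\psi$.

\begin{prop}\label{prop:Flow}
Fix $\eps$ and $a^*$. For large $N$ the solution with data $(\uu_0,\BB_0+\ww)$ is smooth on $[0,t_N]$, and on this interval
\[
\mathcal E(t):=\sup_y\big|\nabla X(t,y)-D(a_{k(y)}(t))\big|\le CN^{-1/8}.
\]
\end{prop}

\begin{proof}
Constants here may depend on everything except $N$. On $[0,t_N]$ we have $Lt\le C$, $\dot a_k\le CL$ and $a_{k+1}-a_k\le C/N$. We work on an interval $[0,T]\subset[0,t_N]$ on which the solution is smooth and $\mathcal E\le1$. There $X$ and its inverse are uniformly Lipschitz, so $\BB$ is bounded in $L^2\cap L^\infty$. For large $N$, Lemma~\ref{lem:Inertia} gives
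\begin{equation}\label{eqn:InertiaSmall}
\norm{\uu}_\infty\le C,\qquad\int_0^T\norm{\dot\uu}_{n,1}\le CL^{-1/2}.
\end{equation}

\emph{Step 1: the force.} Write $\FF=\FF_G+h\sum_j\FF_j$, where $\FF_G=(X_*\GG\cdot\nabla)X_*\GG$, $\FF_j=\Div\Sigma_j$ and
\[
\Sigma_j=X_*\GG\otimes X_*\bb_j+X_*\bb_j\otimes X_*\GG+h\,X_*\bb_j\otimes X_*\bb_j .
\]
The second component of $\cc$ is $O(1/m)$, so $|\cc\cdot\nabla\cc|\le C/\mu$. The $L^{n,1}$ norm of $\rho^{-1}\mathbf 1_{\{|y|<2\rho\}}$ does not depend on $\rho$. Hence $\GG\cdot\nabla\GG$, $\GG\cdot\nabla\bb_j$ and $\bb_j\cdot\nabla\bb_j$ are bounded in $L^{n,1}$, while $\bb_j\cdot\nabla\GG=0$. With $P=\norm{\nabla^2X}_{n,1}$, identity \eqref{eqn:Chain} shows that $\norm{\FF_G}_{n,1}$ and each $\norm{\FF_j}_{n,1}$ are at most $C(1+P)$. Differentiating $\pd_tX=\uu\circ X$ twice gives
\[
\nabla^2X(t)=\nabla X(t)\int_0^t(\nabla X)^{-1}(\nabla^2\uu\circ X)[\nabla X,\nabla X]\rd\tau .
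\]
Thus $P(t)\le C\int_0^t\big(L(1+P)+\norm{\dot\uu}_{n,1}\big)$ by \eqref{eqn:Stokes} and \eqref{eqn:TBounds}. Gronwall's inequality gives $P\le C$, and so
\begin{equation}\label{eqn:EachBounded}
\norm{\TT\FF_G}_\infty+\max_j\norm{\TT\FF_j}_\infty\le C .
\end{equation}

\emph{Step 2: separation of scales.} The tensor $\Sigma_j$ is bounded, and its support lies at distance comparable to $r_j$ from $X(0)=X(t,0)$. With $k=k(y)$ we claim that
\begin{align*}
|\TT\FF_j(X(y))-\TT\FF_j(X(0))|&\le C2^{j-k}\qquad(j<k),\\
|\TT\FF_j(X(y))|&\le C2^{k-j}\qquad(j\ge k).
\end{align*}
When $|j-k|$ exceeds a suitable constant this follows from \eqref{eqn:Kernel} and the homogeneity of $\KK$. Otherwise it follows from \eqref{eqn:EachBounded}. Summing over $j$,
\begin{equation}\label{eqn:Separated}
\nabla\uu(X(y))=h\sum_{j<k(y)}\TT\FF_j(X(0))+O(1+\norm{\dot\uu}_{n,1}).
\end{equation}

\emph{Step 3: the strain of one bump.} Let $y\in\supp\bb_j$. For $0<\tau\le1$ we have $0\le k(\tau y)-j\le1+\log_2(1/\tau)$. Integrating $\nabla X$ along the segment from $0$ to $y$ therefore gives
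\[
|X(y)-X(0)-D(a_j)y|\le C(\mathcal E+1/N)\,r_j .
\]
By \eqref{eqn:Kernel}, $\TT\FF_j(X(0))=\int\KK(X(y)-X(0))\Sigma_j(X(y))\rd y$. In this integral replace $X(y)-X(0)$ by $D(a_j)y$, replace $\nabla X$ by $D(a_j)$, and drop the last term of $\Sigma_j$. The error is $O(\mathcal E+h)$. What remains is the value at $0$ of $\TT\big(\eps e^{a_j}\pd_1(D(a_j)_*\bb_j)\big)$, which equals $\eps\mathcal S_1(a_j)E$ by scaling.

Since $Lh\le1$, \eqref{eqn:Separated} now reads
\begin{equation}\label{eqn:GradU}
\nabla\uu(X(y))=\dot a_{k(y)}E+O\big(L\mathcal E+1+\norm{\dot\uu}_{n,1}\big).
\end{equation}
Comparing $\pd_t\nabla X=(\nabla\uu\circ X)\nabla X$ with $\pd_tD(a_k)=\dot a_kED(a_k)$, we obtain $\mathcal E(t)\le C\int_0^t(L\mathcal E+1+\norm{\dot\uu}_{n,1})$. Hence $\mathcal E\le CL^{-1/2}$, which improves on $\mathcal E\le1$ for large $N$. By \eqref{eqn:InertiaSmall}, \eqref{eqn:GradU} and Corollary~\ref{cor:Continue}, the solution stays smooth while $\mathcal E\le1$. A continuity argument allows us to take $T=t_N$.
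\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Inflation}]
Fix $\eps$ so that \eqref{eqn:Small} is less than $\delta$ for large $N$. From now on constants are independent of both $a^*$ and $N$, and $N$ is large depending on $a^*$. All fields are evaluated at time $t_N$.

The quantity $\norm{\pd_2\psi}_2/(\eps\mu^{n/2})$ is a positive continuous function of $m\ge1$ with a positive limit at infinity, so it is bounded below. Proposition~\ref{prop:Flow} then gives $\norm{X_*\cc}_2\ge ce^{a^*}\mu^{n/2}$. For a test field $\varphi$, an integration by parts shows that
\[
\Big|\int X_*\cc\cdot\varphi\Big|=\Big|\int(\pd_2\psi\,\pd_1X-\pd_1\psi\,\pd_2X)\cdot\varphi(X)\Big|\le2\int|\psi||\pd_1X||\pd_2X||\nabla\varphi(X)| .
\]
Hence $\norm{X_*\cc}_{\dot H^{-1}}\le Ce^{(1-\vartheta)a^*}\mu^{n/2+1}m^{-1}$. From $\norm{f}_2^{1+s}\le C\norm{f}_{H^s}\norm{f}_{\dot H^{-1}}^s$ and $\mu^{n/2-s}m^s=1$ we deduce that
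\[
\norm{X_*\cc}_{H^s}\ge c\,e^{(1+\vartheta s)a^*}.
\]
Let $\zeta$ be a standard cutoff to the ball of radius $r_NN^{-1/2}$ about $X(0)$. For large $N$ we have $X_*\cc=\zeta\BB$, and $\norm{\zeta}_{H^s}\le C$ because $s\le n/2$. Therefore
\[
\norm{X_*\cc}_{H^s}\le C(\norm{\BB}_{H^s}+\norm{\BB}_\infty)\le C\norm{\BB}_{H^s}+Ce^{a^*}.
\]
For $a^*$ large these two bounds force $\norm{\BB}_{H^s}>1/\delta$. Finally $t_N\to0$ as $N\to\infty$.
\end{proof}

\section{Local existence and non-existence in Sobolev spaces}\label{sec:Main}

We now prove Theorem~\ref{thm:Main}. We first treat part (i). We then establish norm inflation for the exponents not covered by Theorem~\ref{thm:Inflation}, and finally convert norm inflation into non-existence by a Baire category argument.

\begin{proof}[Proof of Theorem~\ref{thm:Main}(i)]
Take a smooth datum of norm at most $R$, and apply Lemma~\ref{lem:Tame} with $q=2$ and $\omega_j\equiv1$. While $T\le1$ and $\Theta\le\Theta_0$ we have $M\le e\norm{\BB_0}_\infty\le CR$. For some $\theta>0$ depending on $s-n/2$, Bernstein's inequality gives
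\begin{equation}\label{eqn:ShortTime}
\norm{\uu}_{L^2L^\infty}+\norm{\nabla\uu}_{L^1L^\infty}\le C\sum_j2^{jn/2}\min(1,2^jT^{1/2})\,U_j\le CT^\theta|U|_s\le C(R)T^\theta .
\end{equation}
By continuity and Corollary~\ref{cor:Continue}, the solution is smooth, with $\Theta\le\Theta_0$, on an interval $[0,T_*]$ depending only on $R$.

Let $Y$ be a compact set of data of norm at most $R$, and let $Y'$ be the set of their Fourier truncations to balls. By compactness there are weights $\omega_j\to\infty$ for which $\norm{\uu_0}_{(r)}+\norm{\BB_0}_{(s)}$ is bounded on $Y'$. By Lemma~\ref{lem:Tame}, the high frequencies of the corresponding solutions are uniformly small in $C([0,T_*];\HH^{r,s})$. By Lemma~\ref{lem:Stability}, the solution map on $Y'$ is Lipschitz in $L^2$. It is thus uniformly continuous from $Y'$ into $C([0,T_*];\HH^{r,s})$, and extends continuously to $Y$. The limits are weak solutions. Lemma~\ref{lem:Stability} also shows that any weak solution with the same datum is the limit of the same approximations, which proves uniqueness.
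\end{proof}

The first case of the next proposition is a version of the theorem of \citet{Wang26} at a non-zero datum, and uses the same interaction.

\begin{prop}\label{prop:Gap}
Let $s>n/2$ and $|r-s|>1$, and let $\uu_0,\BB_0\in C_c^\infty$ be divergence-free with $\BB_0\ne0$. Arbitrarily close to $(\uu_0,\BB_0)$ in $\HH^{r,s}$ there are data whose smooth solutions become arbitrarily large in $\HH^{r,s}$ in arbitrarily short time.
\end{prop}

\begin{proof}
Translate so that $\BB_0(0)\ne0$. Choose a divergence-free Schwartz field $\ww$, with Fourier support in an annulus, such that $\varphi=(\BB_0(0)\cdot\nabla)\ww\ne0$. Put $\ww_\lambda=\lambda^{n/2}\ww(\lambda\,\cdot)$, $\varphi_\lambda=\lambda^{n/2}\varphi(\lambda\,\cdot)$ and $T=\lambda^{-2}$, and let $\lambda\to\infty$. Then $|\inner{f}{\varphi_\lambda}|\le C_\rho\lambda^{-\rho}\norm{f}_{H^\rho}$ for every real $\rho$, and by rescaling
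\begin{equation}\label{eqn:Response}
\lambda\int_0^T\inner{\BB_0\cdot\nabla e^{t\Delta}\ww_\lambda}{\varphi_\lambda}\rd t\to c_0,\qquad\lambda\int_0^T\inner{\BB_0\cdot\nabla\ww_\lambda}{e^{t\Delta}\varphi_\lambda}\rd t\to c_0,
\end{equation}
where $c_0=\int_0^1\inner{e^{t\Delta}\varphi}{\varphi}\rd t>0$. Let $K>0$ be arbitrary.

\emph{Case $r<s-1$.} The data $(\uu_0+K\lambda^{1-s}\ww_\lambda,\BB_0)$ converge to $(\uu_0,\BB_0)$ in $\HH^{r,s}$ and are bounded in $\HH^{s-1,s}$. By the previous proof, for large $\lambda$ the solutions are smooth on $[0,T]$, with $\uu$ bounded in $L^\infty H^{s-1}\cap L^2H^s$, $\BB$ bounded in $L^\infty H^s$, and $\norm{\uu}_{L^2L^\infty}\to0$. Thus $\vv=\uu-K\lambda^{1-s}e^{t\Delta}\ww_\lambda$ satisfies
\[
\norm{\vv}_{L^2H^s}\le CT^{1/2}\norm{\uu_0}_{H^s}+C\norm{\BB\otimes\BB-\uu\otimes\uu}_{L^2H^{s-1}}\to0 .
\]
Hence $\norm{\vv}_{L^1H^s}=o(\lambda^{-1})$, and $\norm{\BB-\BB_0}_{L^\infty H^{s-1}}\le C\norm{\uu}_{L^1H^s}=O(\lambda^{-1})$. Fix $s'$ with $\max(n/2,s-1)<s'<s$. By interpolation, $\norm{\uu}_{L^1H^{s'}}=o(\lambda^{-1})$ and $\norm{\BB-\BB_0}_{L^\infty H^{s'}}\to0$. Multiplication maps $H^{s'}\times H^{s-1}$ to $H^{s-1}$, so
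\[
\pd_t\BB-K\lambda^{1-s}\BB_0\cdot\nabla e^{t\Delta}\ww_\lambda=\BB_0\cdot\nabla\vv+(\BB-\BB_0)\cdot\nabla\uu-\uu\cdot\nabla\BB
\]
is $o(\lambda^{-1})$ in $L^1H^{s-1}$. By \eqref{eqn:Response}, $\lambda^s\inner{\BB(T)}{\varphi_\lambda}\to Kc_0$, and so $\liminf\norm{\BB(T)}_{H^s}\ge cK$.

\emph{Case $r>s+1$.} The data $(\uu_0,\BB_0+K\lambda^{1-r}\ww_\lambda)$ converge to $(\uu_0,\BB_0)$ in $\HH^{r,s}$ and are bounded in $\HH^{r,r-1}$. For large $\lambda$ the solutions are smooth and bounded in $\HH^{r,r-1}$ on $[0,T]$, and their time derivatives are bounded in $H^{r-2}$. So $f=\Div(\BB\otimes\BB-\uu\otimes\uu)$ satisfies $\norm{f(t)-f(0)}_{H^{r-3}}\le Ct$, and Duhamel's formula gives
\[
\lambda^r\inner{\uu(T)}{\varphi_\lambda}=\lambda^r\int_0^T\inner{f(0)}{e^{t\Delta}\varphi_\lambda}\rd t+o(1).
\]
Since $r-1>n/2$, the function $f(0)$ is the sum of a fixed $C_c^\infty$ function, the term $K\lambda^{1-r}\BB_0\cdot\nabla\ww_\lambda$, and a remainder that is $o(\lambda^{2-r})$ in $L^2$. By \eqref{eqn:Response} the right-hand side tends to $Kc_0$, and so $\liminf\norm{\uu(T)}_{H^r}\ge cK$.
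\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}(ii)]
Let $\mathcal G_k$ be the set of data that have no weak solution on $[0,1/k]$ whose $\HH^{r,s}$ norm is bounded by $k$. (By weak continuity, a bound for almost every time holds for every time.)

Suppose that a solution is smooth on $[0,t]$, $t\le1/k$, and that its norm at time $t$ exceeds $k$. Then its datum lies in the interior of $\mathcal G_k$. If not, it would be a limit of data with weak solutions bounded by $k$. At time $t$ these converge in $L^2$ to the smooth solution, by Lemma~\ref{lem:Stability}, which contradicts the lower semicontinuity of the norm.

Divergence-free $C_c^\infty$ pairs are dense in $\HH^{r,s}$. Hence, by Theorem~\ref{thm:Inflation} if $s\le n/2$ and by Proposition~\ref{prop:Gap} otherwise, each $\mathcal G_k$ has dense interior. The intersection of these interiors is the required set.
\end{proof}

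\begin{proof}[Proof of Corollary~\ref{cor:Rest}]
Repeat this argument with $r=0$ and $\uu_0=0$, letting $\BB_0$ range over the closure in $H^s\cap L^\infty$ of the divergence-free fields in $C_c^\infty(\Omega)$, for an open ball $\Omega$. This proves the first claim. If a distributional solution lies in $L^\infty H^{n/2}\subset L^\infty(H^1\cap L^4)$, then its time derivative lies in $L^\infty H^{-1}$. It is then continuous in $L^2$ and satisfies the energy identity, so it is a weak solution.
\end{proof}

\section{Finite-time blow-up}\label{sec:Blowup}

In this section we prove Theorem~\ref{thm:Blowup}. The field is a sum of layers at decreasing scales. Each begins as a thin sheet close to the plane $x_1=0$, made of many small cells and carrying a weak field. Once a layer has been stretched far enough along the $x_1$ axis, its magnetic tension adds to the stretching of all the layers inside it. We shall show that the layers become active one after another, at times that accumulate. The oscillation within a layer is transverse to the field, so it does not enlarge $(\BB\cdot\nabla)\BB$. For this reason we estimate the force, and not the derivatives of $\BB$.

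Let $\KK_0$ be the $(1,1)$ entry of $\KK\,(\eone\otimes\eone)$. The following lemma is proved in Appendix~\ref{app:Profiles}.

\begin{lemma}\label{lem:Profile2}
There are $A\ge2$ and $\varrho>0$, depending only on $n$, with the following property. For every $H>0$ there is a $\chi\in C_c^\infty(\{\varrho<|z'|<2\varrho\})$, depending only on $|z_1|$ and $|z'|$, such that
\[
\mathcal S_2(a):=e^{2a}\int\KK_0(D(a)z)\chi(z)^2\rd z
\]
satisfies $\mathcal S_2\ge2$ on $[0,H]$ and $|\mathcal S_2(a)|\le(A-1)\min(1,e^{a/2})$ on $\R$.
\end{lemma}

Fix $\gamma=\min\{1/(200A),\,1-n/q\}$, $H=15A/\gamma$ and the corresponding $\chi$. For a small $\alpha\in(0,1)$, to be chosen later, let $J=\lceil1/(\alpha\gamma)\rceil$. Layers are indexed by $j\ge-J$, and we set
\[
W_j=12\gamma^{-1}e^{\alpha\gamma j},\qquad w_j=\alpha\gamma W_j .
\]
Summing the geometric series gives
\begin{equation}\label{eqn:Sums}
\tfrac12W_j\le\sum_{i\le j}w_i\le2W_j\qquad(j\ge0).
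\end{equation}

\subsection{A system of differential inequalities}
In the next lemma $\sigma_j$ stands for the strain produced by layer $j$, and $a_j$ for the logarithm of its elongation.

\begin{lemma}\label{lem:ODE}
Let $N\ge1$ and $T>0$. For $-J\le j\le N$ let $\sigma_j\in C([0,T])$, and put
\begin{equation}\label{eqn:aj}
a_j(t)=-\alpha j+\sum_{i<j}\int_0^t\sigma_i,\qquad p_j=w_j\min(1,e^{a_j/2}).
\end{equation}
Suppose that $a_N<0$ on $[0,T)$ and that, for every $j$,
\begin{equation}\label{eqn:Hyp}
|\sigma_j|\le Ap_j,\qquad\sigma_j\ge w_j\ \text{ whenever }a_j\ge0 .
\end{equation}
Let $t_j$ be the first time at which $a_j\ge0$, or $T$ if there is none. Then:
\begin{enumerate}
\item[(a)] $0=t_0\le\dots\le t_N=T\le\frac12$ and $t_{j+1}-t_j\le3\alpha/W_j$ for $0\le j<N$. If $a_N(T)=0$, then also $t_{j+1}-t_j\ge\alpha/(4AW_j)$.
\item[(b)] If $0\le k\le j$ and $t\le t_k$, then $a_j(t)\le-\alpha(j-k)/2$ and $\sum_{i\ge k}p_i(t)\le16\gamma W_k$.
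\item[(c)] For every $j$ we have $\dot a_j\ge0$, $a_j\le14A/\gamma$ and $\int_0^Tp_j\le7\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $t_j=0$ for $j\le0$, that $e^{\alpha\gamma}\le2$, and that $\sum_{l\ge0}e^{(\gamma-1/4)\alpha l}\le16/\alpha$. We prove by induction on $j\ge0$ that
\begin{equation}\label{eqn:Induction}
\int_0^{t_j}p_j\le\frac{\alpha}{2A}.
\end{equation}
This is trivial for $j=0$. Suppose that it holds for $0,\dots,j$, where $j<N$. For $0\le k\le j$ we have $a_{k+1}-a_k=-\alpha+\int_0^t\sigma_k$, and so
\begin{equation}\label{eqn:Spacing}
-\tfrac32\alpha\le a_{k+1}-a_k\le-\tfrac12\alpha\qquad\text{on }[0,t_k].
\end{equation}
Hence $t_k\le t_{k+1}$, and $a_{j+1}\le-\alpha(j-k)/2$ on $[0,t_{k+1}]$.

Next, for $i=-J,\dots,j$ in turn, \eqref{eqn:Hyp} shows that on $(t_i,T]$ we have $\dot a_i\ge0$, hence $a_i\ge0$, hence $\sigma_i\ge w_i$. By \eqref{eqn:Sums}, $\dot a_{k+1}\ge W_k/2$ on $(t_k,T]$. If $t_k<T$ then $a_{k+1}(t_k)\ge-\frac32\alpha$, so in all cases $t_{k+1}-t_k\le3\alpha/W_k$. Therefore
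\[
\int_0^{t_{j+1}}p_{j+1}\le\alpha\gamma W_{j+1}\sum_{k=0}^j\frac{3\alpha}{W_k}e^{-\alpha(j-k)/4}\le96\alpha\gamma\le\frac\alpha{2A},
\]
which completes the induction.

Part (b) follows from \eqref{eqn:Spacing}. Summing the bounds on $t_{k+1}-t_k$ gives $T-t_j\le6/(\gamma W_j)$ for $j\ge0$, and in particular $T\le\frac12$. If $a_N(T)=0$, then (b) shows that $a_j(t_j)=0$ for $0\le j\le N$. The lower bound in (a) then follows from $a_{j+1}(t_j)\le-\alpha/2$ and $\dot a_{j+1}\le2AW_j$.

For (c), let $t\in(t_k,t_{k+1}]$. If $j\le k+1$, every term of $\dot a_j$ is positive. If $j>k+1$, then $\dot a_j\ge W_k/2-16A\gamma W_{k+1}>0$ by (b). For $j\ge0$ we have $a_j\le2AW_j(T-t_j)\le12A/\gamma$, and for $j<0$ we have $a_j\le\alpha J+2AW_0T\le14A/\gamma$. Finally $w_j(T-t_j)\le6\alpha$ for every $j$, and we add \eqref{eqn:Induction}.
\end{proof}

\subsection{Finitely many layers}
Until further notice, constants depend only on $n$ and $q$ (and so may depend on $\gamma$, $H$ and $\chi$), but not on $\alpha$, $j$ or $N$. Put
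\[
\ell_j=\alpha^84^{-j-J},\qquad m_j=\alpha^{-1}e^{(1+\vartheta)\alpha j},\qquad\vv_j=V\Big[\sqrt2\,\chi(z)\frac{\sin(m_j|z'|)}{m_j|z'|}\Big].
\]
Note that $m_j\ge c/\alpha$. We label the points of layer $j$ by $z\in\supp\chi$, and define
\[
\BB_{0,j}(y)=w_j^{1/2}D(-\alpha j)\,\vv_j(z),\qquad y=\ell_jD(-\alpha j)z .
\]
These fields are divergence-free, and for small $\alpha$ they are supported in disjoint ranges of $|y'|$. Direct differentiation shows that
\[
\vv_j=\bar\vv_j+O(1/m_j),\qquad\bar\vv_j:=\sqrt2\,\chi\cos(m_j|z'|)\,\eone,
\]
and that the first component of $\vv_j\cdot\nabla\vv_j$ is $O(1)$ while the others are $O(1/m_j)$. By the choice of $m_j$ there is a $C_0\ge1$ such that
\begin{equation}\label{eqn:Initial}
\big|w_j^{-1/2}e^{\alpha j}\BB_{0,j}(y)-\bar\vv_j(z)\big|\le C_0\alpha,\qquad\norm{\BB_{0,j}\cdot\nabla\BB_{0,j}}_{2n}\le C_0w_je^{-\alpha j}\ell_j^{-1/2}.
\end{equation}

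Consider the smooth solution with data $(0,\sum_{j\le N}\BB_{0,j})$. Let $\BB_j=X_*\BB_{0,j}$ and $\FF_j=\Div(\BB_j\otimes\BB_j)$. The supports remain disjoint, so $\FF=\sum_j\FF_j$. For $Q\in O(1)\times O(n-1)$ we have $\BB_{0,j}(Qy)=Q_{11}Q\BB_{0,j}(y)$, and \eqref{eqn:MHD} is invariant under $\BB\mapsto-\BB$. By uniqueness $\uu(Qx)=Q\uu(x)$, and likewise for each $\FF_j$. In particular
\begin{equation}\label{eqn:Symmetry}
\uu(0)=0,\qquad u_1(0,x')=0,\qquad\TT\FF_j(0)=\sigma_j(t)E
\end{equation}
for some scalars $\sigma_j$. Define $a_j$ and $p_j$ by \eqref{eqn:aj}, and introduce the normalised position, field and force
\[
Z_j=\frac{D(-a_j)X(t,y)}{\ell_j},\qquad Y_j=\frac{\BB(t,X(t,y))}{w_j^{1/2}e^{a_j}},\qquad f_j=\frac{\ell_j^{1/2}\norm{\FF_j}_{2n}}{w_je^{a_j}} .
\]

\begin{prop}\label{prop:Layers}
If $\alpha$ is small enough, then for every $N\ge1$ the solution is smooth up to a first time $T$ at which $a_N=0$. On $[0,T]$ we have \eqref{eqn:Hyp} and, for all $j$ and all $z\in\supp\chi$,
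\begin{equation}\label{eqn:Boot}
a_j\le H,\qquad|Z_j-z|\le\alpha^{1/2},\qquad|Y_j-\bar\vv_j|\le\alpha^{1/2},\qquad f_j\le2C_0 .
\end{equation}
Moreover $\norm{\uu}_\infty\le C$, and $\int_0^{t_k}\norm{\nabla\uu}_\infty\le CW_k$ for $0\le k\le N$.
\end{prop}

\begin{proof}
By \eqref{eqn:Initial}, the inequalities \eqref{eqn:Boot} hold strictly at $t=0$. Suppose that the solution is smooth and satisfies \eqref{eqn:Boot} on some interval $[0,T]$, with $a_N<0$ on $[0,T)$. We shall improve \eqref{eqn:Boot}. Let $R_j=\ell_je^{-\vartheta a_j}$. Since $a_j\le H$, we have $\ell_j|D(a_j)|\le CR_j$. So on layer $j$,
\begin{equation}\label{eqn:Location}
cR_j\le|X'|\le|X|\le CR_j,\qquad|X-\ell_jD(a_j)z|\le C\alpha^{1/2}R_j .
\end{equation}

\emph{Step 1: the strain of one layer.} We compute $\sigma_j$ from \eqref{eqn:Kernel}, with $z$ as the variable of integration. The Jacobian is $\ell_j^n\le CR_j^n$, so \eqref{eqn:Boot} and \eqref{eqn:Location} give
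\[
\sigma_j=w_je^{2a_j}\Big(\int\KK_0(D(a_j)z)\,\chi^2\,\big(1+\cos(2m_j|z'|)\big)\rd z+O(\alpha^{1/2})\Big).
\]
On $\supp\chi$ the function $\KK_0(D(a)z)$ and its $z'$ derivatives are bounded uniformly for $a\le H$. An integration by parts in $|z'|$ shows that the cosine contributes $O(1/m_j)=O(\alpha)$ to the integral. Thus $|\sigma_j-w_j\mathcal S_2(a_j)|\le C\alpha^{1/2}p_j$. For small $\alpha$, Lemma~\ref{lem:Profile2} gives \eqref{eqn:Hyp}, and Lemma~\ref{lem:ODE} applies. In particular $T\le\frac12$, $a_j\le14A/\gamma<H$ and $|a_{j+1}-a_j|\le C\alpha$. Hence $\frac18\le R_{j+1}/R_j\le\frac12$ and $R_j\le R_{-J}\le1$.

\emph{Step 2: inertia.} Layer $j$ has volume at most $C\ell_j^n$, and $|\BB_j|\le Cw_j^{1/2}$. So $\norm{\BB}_{L^2\cap L^{8n}}\le C\sum_jw_j^{1/2}\ell_j^{1/8}\le C\alpha$. Lemmas~\ref{lem:Inertia} and~\ref{lem:ODE}(c) give $\norm{\uu}_\infty\le C$ and
\begin{equation}\label{eqn:Errors}
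\int_0^Tg_j\le C\alpha,\qquad\text{where}\quad g_j:=\sum_i2^{-|i-j|/2}p_i+\norm{\dot\uu}_{L^{3/2}\cap L^{2n}} .
\end{equation}

\emph{Step 3: the velocity near one layer.} The force $\FF_i$ is supported in $\{|x|\le CR_i\}$, and
\[
\norm{\FF_i}_{2n}\le2C_0w_ie^{(1-\vartheta/2)a_i}R_i^{-1/2}\le Cp_iR_i^{-1/2}.
\]
From \eqref{eqn:TBounds}, Morrey's inequality and the size of the kernel of $\TT$ we obtain
\begin{gather*}
\norm{\nabla\TT\FF_i}_{2n}\le Cp_iR_i^{-1/2},\qquad|\TT\FF_i(x)-\sigma_iE|\le Cp_i(|x|/R_i)^{1/2},\\
|\TT\FF_i(x)|\le Cp_i\min\{1,(R_i/|x|)^{n-1}\}.
\end{gather*}
Also $|\nabla\TT\FF_i(x)|\le Cp_iR_i^{n-1}|x|^{-n}$ once $|x|/R_i$ exceeds a suitable constant. Now write
\[
\nabla\uu-\dot a_jE=\sum_{i<j}(\TT\FF_i-\sigma_iE)+\sum_{i\ge j}\TT\FF_i-\TT\dot\uu .
\]
The bounds above yield
\begin{align}
|\nabla\uu(x)-\dot a_jE|&\le Cg_j(R_j/|x|)^{1/2}\qquad(0<|x|\le CR_j),\label{eqn:Near}\\
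\norm{\nabla^2\uu}_{L^{2n}(\supp\BB_j)}&\le Cg_jR_j^{-1/2}.\label{eqn:Second}
\end{align}
For \eqref{eqn:Second} we use the $L^{2n}$ bound on $\nabla\TT\FF_i$ when $i\le j+C$, and the pointwise bound otherwise. We also have $\norm{\nabla\uu}_\infty\le C\sum_ip_i+C\norm{\dot\uu}_{n,1}$. With \eqref{eqn:Sums} and Lemma~\ref{lem:ODE}(b), this gives $\int_0^{t_k}\norm{\nabla\uu}_\infty\le CW_k$.

\emph{Step 4: closing the estimates.} Let $X$ be a point of layer $j$. Integrate \eqref{eqn:Near} along the segments from $(0,X')$ to $X$ and from $0$ to $X$. By \eqref{eqn:Symmetry} and \eqref{eqn:Location},
\[
|u_1(X)-\dot a_jX_1|\le Cg_j|X_1|,\qquad|\uu'(X)+\vartheta\dot a_jX'|\le Cg_jR_j .
\]
Together these say that $|\pd_tZ_j|\le Cg_j$, so $|Z_j-z|\le C\alpha$ by \eqref{eqn:Errors}.

Next, $\pd_tY_j=(\nabla\uu(X)-\dot a_jI)Y_j$ and $(E-I)\bar\vv_j=0$, so
\[
\pd_t(Y_j-\bar\vv_j)=\dot a_j(E-I)(Y_j-\bar\vv_j)+O(g_j).
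\]
The matrix $\dot a_j(E-I)$ is negative semidefinite. Hence $|Y_j-\bar\vv_j|\le C\alpha$ by \eqref{eqn:Initial} and \eqref{eqn:Errors}.

Finally, $\FF_j\circ X=(\BB_{0,j}\cdot\nabla)^2X$ by \eqref{eqn:Chain}. Differentiating in time,
\[
(\pd_t+\uu\cdot\nabla)\FF_j=(\nabla\uu)\FF_j+\nabla^2\uu[\BB_j,\BB_j].
\]
By \eqref{eqn:Near} and \eqref{eqn:Second},
\[
\frac{\mathrm d}{\mathrm dt}\norm{\FF_j}_{2n}\le(\dot a_j+Cg_j)\norm{\FF_j}_{2n}+Cg_jw_je^{2a_j}R_j^{-1/2}.
\]
As $a_j\le H$, this gives $\dot f_j\le Cg_j$, and so $f_j\le C_0+C\alpha$.

For small $\alpha$, all the inequalities \eqref{eqn:Boot} have now been strictly improved. By Corollary~\ref{cor:Continue} the solution stays smooth while they hold. By continuity they persist for as long as $a_N<0$, and since $T\le\frac12$ throughout, $a_N$ must reach $0$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:Blowup}]
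Fix $\alpha$ as in Proposition~\ref{prop:Layers}, so small that also $\sup|\bar\vv_j|\ge2\alpha^{1/2}$ for all $j$. Constants may now depend on $\alpha$. We have $|\BB_{0,j}|\le Cw_j^{1/2}e^{-\alpha j}$ and $|\nabla\BB_{0,j}|\le Cw_j^{1/2}\ell_j^{-1}$. By interpolation, for $0<s'<1$,
\[
\norm{\BB_{0,j}}_{B^{s'}_{q,2}}\le Cw_j^{1/2}e^{-(1-s')\alpha j}\ell_j^{\,n/q-s'} .
\]
Since $\gamma\le1-n/q$, the right-hand side decays geometrically in $j$ when $s'=n/q$, and hence also for some $s'\in(n/q,1)$. Fix $s\in(n/q,s')$. Then $\BB_0=\sum_j\BB_{0,j}$ lies in $B^{s'}_{q,2}\subset W^{s,q}$. It has compact support and is smooth away from the origin.

Let $(\uu^N,\BB^N)$ be the solutions of Proposition~\ref{prop:Layers}, and $t_k^N$ the corresponding times. Along a subsequence, $t_k^N\to t_k$ for every $k$. By Lemma~\ref{lem:ODE}(a), the $t_k$ increase to some $T_*\in(0,\frac12]$, and
\begin{equation}\label{eqn:Times}
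c/w_k\le T_*-t_k\le C/w_k .
\end{equation}
Let $t\in[t_k^N,t_{k+1}^N]$. By Lemma~\ref{lem:ODE} we have $0\le a_j\le H$ for $j\le k$, and $a_j\le-\alpha(j-k-1)/2$ for $j>k$. By \eqref{eqn:Boot}, $\norm{\BB^N(t)}_\infty^2$ is comparable to $\max_jw_je^{2a_j}$. Hence
\begin{equation}\label{eqn:Size}
cw_k\le\norm{\BB^N(t)}_\infty^2\le Cw_k .
\end{equation}

Let $T<T_*$. By \eqref{eqn:Size}, Proposition~\ref{prop:Layers} and Corollary~\ref{cor:Continue}, the solutions with $N$ large are uniformly bounded in $B^{s'+1}_{q,2}\times B^{s'}_{q,2}$ on $[0,T]$. Their time derivatives are bounded in $W^{-1,q}$, so they are equicontinuous with values in $W^{s+1,q}\times W^{s,q}$. As $W^{s,q}$ embeds in a H\"older space, a subsequence converges locally uniformly on $[0,T_*)\times\R^n$ to a solution in $C([0,T_*);W^{s+1,q}\times W^{s,q})$ with bounded energy and velocity. The supports of the $\BB^N$ stay in a fixed ball, so \eqref{eqn:Size} passes to the limit. Together with \eqref{eqn:Times} it gives the stated rate.

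It remains to prove uniqueness. \citet[Theorem 1.1]{LTY17} show that, for $n\ge2$ and $1\le q\le2n$, solutions are unique in the class
\[
\uu\in C([0,T];\dot B^{n/q-1}_{q,1})\cap L^1(0,T;\dot B^{n/q+1}_{q,1}),\qquad\BB\in C([0,T];\dot B^{n/q}_{q,1}).
\]
Every solution in $C([0,T];W^{s+1,q}\times W^{s,q})$ with $\uu_0=0$ lies in this class. Indeed, $W^{s,q}$ is an algebra contained in $\dot B^{n/q}_{q,1}$, so $\pd_t\uu=\PP\Div(\nabla\uu+\BB\otimes\BB-\uu\otimes\uu)$ is continuous with values in $\dot B^{n/q-1}_{q,1}$.
\end{proof}

\section{Conclusion}

Theorem~\ref{thm:Main} decides the local solvability of \eqref{eqn:MHD} in $H^r\times H^s$ for all $r\ge0$ and $s>0$. Theorem~\ref{thm:Blowup} shows that the local theory based on $L^q$, $q>n$, cannot be made global, even in two dimensions. We have not been able to decide whether the solutions of Theorem~\ref{thm:Main}(i), or smooth solutions, can blow up. Our construction does not reach them: its $j$th layer satisfies $\norm{\nabla\BB_{0,j}}_{L^n}\ge cw_j^{1/2}$, the activation times accumulate only because the $w_j$ are unbounded, and $H^{n/2}\subset W^{1,n}$.

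\appendix
\section{Construction of the two profiles}\label{app:Profiles}

Below, $c_n$ denotes positive constants depending only on $n$.

\begin{proof}[Proof of Lemma~\ref{lem:Profile1}]
Take $\bb=V[\phi]$, where $\phi=\phi(y_1,|y'|)\ge0$ is a non-zero smooth function with compact support in $\{\frac12<|y|<1,\ |y'|<|y_1|\}$. The field $D(a)_*\bb$ is equivariant under $O(n-1)$, so the matrix in question has the form $\mathcal S_1(a)E$. This field is divergence-free, and its first component is $e^a\Div'(x'\phi_a)$, where $\phi_a=\phi\circ D(-a)$. The fundamental solution $\Gamma$ of $-\Delta$ satisfies $x'\cdot\nabla'\Gamma=-c_n|x'|^2|x|^{-n}$. Hence
\[
\mathcal S_1(a)=e^{2a}\int\pd_1^2\Gamma\,\Div'(x'\phi_a)\rd x=c_ne^{2a}\int\phi_a\,|x'|^2\,\frac{(n+2)x_1^2-|x|^2}{|x|^{n+4}}\rd x .
\]
For $a\ge0$ the support of $\phi_a$ lies in $\{|x'|<|x_1|\}$, where the last factor is positive.
\end{proof}

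\begin{proof}[Proof of Lemma~\ref{lem:Profile2}]
The $(1,1)$ entry $G_{11}$ of the fundamental solution of the Stokes equations satisfies
\[
\pd_1G_{11}=c_nx_1\frac{|x|^2-nx_1^2}{|x|^{n+2}}=c_nx_1\pd_1(x_1|x|^{-n}),
\]
and $\KK_0=\pd_1^2G_{11}$. We look for $\chi$ in the form $f(z_1)g(z')$, where $f$ is even and $g\ne0$ is a fixed radial bump function supported in $\{1<|z'|<2\}$. Put $\tilde f=(z_1\pd_1)^2(f^2)$. Two integrations by parts give
\[
\mathcal S_2(a)=c_ne^{2a}\int|D(a)z|^{-n}\tilde f(z_1)g(z')^2\rd z .
\]
It suffices to find $a_0$ and $c,C>0$, independent of $H$, such that for a suitable $f$
\begin{equation}\label{eqn:Enough}
|\mathcal S_2(a)|\le C\min(1,e^{2a})\ \text{ on }\R,\qquad\mathcal S_2\ge c\ \text{ on }[a_0,a_0+H].
\end{equation}
Indeed, replacing $\chi$ by $K\chi\circ D(-a_0)$ replaces $\mathcal S_2(a)$ by $K^2e^{-2a_0}\mathcal S_2(a+a_0)$.

If $n=2$, let $f\ne0$ be a bump function supported in $\{1<|z_1|<2\}$. On $\supp\chi$ we have $e^{2a}|D(a)z|^{-2}=(z_1^2+e^{-4a}z_2^2)^{-1}\le\min(1,e^{4a})$. As $a\to\infty$,
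\[
\mathcal S_2(a)\to c_2\int z_1^{-2}\tilde fg^2=c_2\int z_1^{-2}f^2g^2>0,
\]
and \eqref{eqn:Enough} follows.

If $n\ge3$, let $\theta=2(n-1)/n$, so that $\theta<n-1$. With $\lambda=e^{n\vartheta a}$ we have $e^{2a}=\lambda^\theta$, and the substitution $\tau=\lambda z_1$ gives
\[
\mathcal S_2(a)=c_n\int(\tau^2+|z'|^2)^{-n/2}\,\lambda^\theta\tilde f(\tau/\lambda)\,g(z')^2\rd\tau\rd z' .
\]
Let $\zeta\in C_c^\infty(-2,2)$ be even and equal to $1$ on $[-1,1]$, and take
\[
f=|z_1|^{\theta/2}\zeta(z_1)\big(1-\zeta(z_1/\eps)\big),\qquad0\le\eps<1,
\]
omitting the last factor when $\eps=0$. Then $|\tilde f|\le C|z_1|^\theta\mathbf 1_{\{|z_1|<2\}}$ uniformly in $\eps$, so
\[
|\mathcal S_2(a)|\le C\int_{|\tau|<2\lambda}|\tau|^\theta(1+\tau^2)^{-n/2}\rd\tau\le C\min(1,\lambda^\theta).
\]
When $\eps=0$ we have $\lambda^\theta\tilde f(\tau/\lambda)\to\theta^2|\tau|^\theta$ as $a\to\infty$. By dominated convergence there are $a_0$ and $c>0$ such that, in this case, $\mathcal S_2\ge2c$ on $[a_0,\infty)$. As $\eps\to0$, the function $\mathcal S_2$ converges to its value at $\eps=0$, locally uniformly in $a$. Given $H$, any sufficiently small $\eps>0$ therefore gives a smooth $f$ satisfying \eqref{eqn:Enough}.
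\end{proof}

\end{document}
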